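# The least height of a theta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-zero section of every ample line bundle on an abelian variety over $\overline{\mathbb Q}$ has height at least half the least Faltings height in the isogeny class. The bound is optimal, and has no error term in the degree, the dimension or the field of definition. It bounds the essential minimum of a hypersurface in the shape predicted by David and Philippon, up to explicit local terms. The proof rests on an optimal bound for the discriminant of a finite set of torsion points, which needs no hypothesis on the type of reduction.

## 1. Introduction

This article concerns the way in which lower bounds of Bogomolov type depend on the ambient abelian variety.

Let $A$ be an abelian variety of dimension $g$ over $\overline{\mathbb Q}$, and $\hat h$ the Néron–Tate height of a symmetric ample line bundle.

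**Definition 1.1.** The essential minimum $\hat\mu_{\rm ess}(V)$ of a subvariety $V$ is the infimum of the $\theta>0$ such that the points of $V$ with $\hat h\le\theta$ are Zariski dense in $V$.

By the theorems of Ullmo [U] and Zhang [Z2], it vanishes only for torsion cosets. Let $\omega(V)$ be the least degree of a hypersurface containing $V$. Following Amoroso and David [AD], who treated tori, Galateau [G] proved the following bound.

**Theorem 1.2** (Galateau). *Suppose that $A$ has $p$-rank $0$ or $g$ at a positive density of primes. If $V\subsetneq A$ has codimension $r\le2$ and lies in no translate of a proper abelian subvariety, then*
$$\hat\mu_{\rm ess}(V)\ge C(A)\,\omega(V)^{-1}\big(\log(3\deg V)\big)^{-\lambda(r)}.$$

This is nearly optimal in $V$, but the method loses in the height of $A$. David and Philippon [DP] ask for a bound that is inverse linear in $\omega(V)$ and *grows* linearly with that height.

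For a hypersurface, the height of $A$ enters through an equation. Let $L$ be an ample line bundle, rigidified at the origin and endowed with its canonical metrics. Let $s\neq0$ be a section of $L$ defined over a number field $K$. At a finite place $v$, let $\|s\|_v$ be the supremum of $\|s(x)\|_v$ on $A(\overline K_v)$. At an infinite place, let it be the $L^2$ norm for the Haar probability measure.

**Definition 1.3.** The height of $s$ is
$$h(s)=\sum_v\epsilon_v\log\|s\|_v,\qquad \epsilon_v=\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}.$$

It depends only on the divisor of $s$. Write $h(A)$ for the stable Faltings height, normalized as below. The basic result is due to Moret-Bailly [MB1] and Bost [B1, B2].

**Theorem 1.4** (Moret-Bailly, Bost). *If $L$ is symmetric, then $H^0(A,L)$ is semistable, of slope $-\frac12h(A)+\frac14\log h^0(A,L)$. In particular,*
$$h(s)\ \ge\ \tfrac12h(A)-\tfrac14\log h^0(A,L).\tag{1}$$

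For principal polarizations, (1) is an equality. It underlies the formulas of Autissier [A] and of de Jong and Shokrieh [dJS] for the height of a theta divisor. Lin, Lu and Yap [LLY] recently used the same slope formula in their proof of uniform height gaps for divisors. But (1) says nothing once the degree of $L$ is large.

### Results

Let $h_{\min}(A)$ be the infimum of $h(A')$ over the abelian varieties $A'$ isogenous to $A$ over $\overline{\mathbb Q}$. Our main result removes the degree from (1).

**Theorem 1.5.** *For every abelian variety $A$ over $\overline{\mathbb Q}$, every ample line bundle $L$ on $A$ and every non-zero $s\in H^0(A,L)$,*
$$h(s)\ \ge\ \tfrac12\,h_{\min}(A).$$
*If $A$ is an elliptic curve, or the eighth power of an abelian variety, the right-hand side is the infimum of $h(s)$ over all pairs $(L,s)$.*

**Remark.** Pulling back by an isogeny does not change $h(s)$, whereas $h(A)$ is unbounded on an isogeny class. So $h_{\min}(A)$ cannot be replaced by any positive multiple of $h(A)$.

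To return to the essential minimum, let $V=\operatorname{div}(s)$ and put
$$I(V)=\sum_v\epsilon_v\Big(\log\|s\|_v-\int\log\|s(x)\|_v\,d\mu_v(x)\Big),$$
where $\mu_v$ is the canonical probability measure on $A_v^{\rm an}$. Each term is non-negative, and the places of good reduction contribute nothing. For theta divisors these are the local invariants of [A] and [dJS].

**Corollary 1.6.** *Let $L_1$ be symmetric and ample. Let $V$ be an irreducible ample hypersurface, and $D>0$ a number such that $DL_1-V$ is nef. Then, for the height attached to $L_1$,*
$$\hat\mu_{\rm ess}(V)\ \ge\ \frac{h_{\min}(A)-2I(V)}{2gD}.$$

This falls short of the conjecture of David and Philippon. It concerns only hypersurfaces, and we do not know how to remove $I(V)$, which can be large. What we settle completely is the corresponding question for the height $h(s)$ of the equation.

The theorem also bounds the slope of a linear system in terms of its rank alone.

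**Corollary 1.7.** *Every subspace $W\subset H^0(A,L)$ of dimension $d\ge1$ has slope*
$$\hat\mu(W)\le-\tfrac12h_{\min}(A)+\tfrac1{2d}\log d!.$$

The stretched embedding used in [G] keeps the difference between the projective height $h_{\mathbb P}$ and the canonical height bounded while the degree grows. The next statement shows that no choice of embedding makes this difference small compared with $h_{\min}(A)$.

**Corollary 1.8.** *Let $\varphi:A\to\mathbb P^n$ be a finite morphism and $L=\varphi^*\mathcal O(1)$. Then*
$$\sup_{x\in A(\overline{\mathbb Q})}\big(h_{\mathbb P}(\varphi(x))-\hat h_L(x)\big)\ \ge\ \tfrac12h_{\min}(A).$$

The main ingredient measures how closely torsion points can cluster, at all primes together. Let $X$ be a finite non-empty set of torsion points. Take $K$ such that these points are rational and $A$ is semistable. The ring $\mathcal O_X$ of the closure of $X$ in the Néron model is an order in $\mathcal O_K^X$. Its logarithmic root discriminant
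$$\rho(X)=\frac{2\log[\mathcal O_K^X:\mathcal O_X]}{|X|\,[K:\mathbb Q]}\tag{2}$$
does not depend on $K$.

**Theorem 1.9.** *For every finite non-empty set $X$ of torsion points of $A$,*
$$\rho(X)\ \le\ \tfrac12\log|X|+h(A)-h_{\min}(A).$$
*Neither the coefficient $\frac12$ nor the constant can be lowered. Equality can hold only if $X$ is a coset of a subgroup.*

For roots of unity the analogous bound is $\rho(X)\le\log|X|$, which is Hadamard's inequality for a Vandermonde determinant.

### Plan of the article

Section 2 contains the $p$-adic part of the proof. We show that, in a finite flat commutative group scheme, the subsets maximizing $\rho(X)-\frac12\log|X|$ are cosets. Faltings' isogeny formula then gives Theorem 1.9.

Two ideas in that section come from elsewhere. One is compression, as used for discrete isoperimetric inequalities [BL]. The other is to apply an automorphism to the square of an extremizer, as in Lieb's work on Gaussian kernels [L]. That extremizers are subgroups is also familiar from discrete Brascamp–Lieb inequalities [BJ].

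Section 3 recalls what we need about cubical models. In Section 4, Zarhin's trick turns $s$ into a sum of theta functions of principal polarizations, indexed by a set $X$ of characters. In Section 5 we compare the norm of this sum with the norms of its terms. The finite places lose at most $\rho(X)$, and the infinite places gain $\frac12\log|X|$. Section 6 proves the corollaries.

### Normalizations

Absolute values extend the usual ones on $\mathbb Q$. Let $h_F(A)$ be the stable Faltings height for the norm $\|\alpha\|^2=(2\pi)^{-g}|\int\alpha\wedge\bar\alpha|$, as in [G]. We put $h(A)=h_F(A)+\frac g2\log2\pi$.

This number is non-negative [B1], additive on products, and the same for $A$ and its dual $\hat A$ [R2]. We write
$$\delta(A)=h(A)-h_{\min}(A).$$

## 2. A $p$-adic key lemma

### 2.1. The index of a finite set

Let $R$ be a discrete valuation ring with valuation $\operatorname{ord}$, and $\Gamma$ a finite set. An *order on $\Gamma$* is an $R$-subalgebra $\mathcal O\subset R^\Gamma$ of finite colength. For $X\subset\Gamma$, let $\mathcal O_X$ be the image of $\mathcal O$ under restriction to $X$, and put
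$$i(X)=\operatorname{length}(R^X/\mathcal O_X).$$
For $Y\subset\Gamma$ and $x\notin Y$, put
$$d(x,Y)=\min\{\operatorname{ord}f(x):\ f\in\mathcal O,\ f|_Y=0\}.$$

The following is the classical bound for the conductor of a one-dimensional ring.

**Lemma 2.1.** *We have $\sum_{x\in X}d(x,X\smallsetminus\{x\})\le2\,i(X)$.*

**Proof.** The kernel of $\mathcal O_{Y\cup\{x\}}\to\mathcal O_Y$ consists of the functions supported at $x$ whose value has order at least $d(x,Y)$. Hence $i(Y\cup\{x\})=i(Y)+d(x,Y)$.

Order $X$ totally. Adding its points in increasing order, and then in decreasing order, we get
$$\sum_xd(x,X_{<x})=i(X)=\sum_xd(x,X_{>x}).$$
The product of a function vanishing on $X_{<x}$ and one vanishing on $X_{>x}$ vanishes on $X\smallsetminus\{x\}$. So $d(x,X\smallsetminus\{x\})\le d(x,X_{<x})+d(x,X_{>x})$, and we sum over $x$. ∎

### 2.2. Compression

Let $\mathcal O$ and $\mathcal O'$ be orders on $\Gamma$ and $\Gamma'$. Give $\Gamma\times\Gamma'$ the order $\mathcal O\otimes\mathcal O'$. The formula for the determinant of a tensor product shows that
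$$i(X\times X')=|X'|\,i(X)+|X|\,i(X').\tag{3}$$
For an arbitrary non-empty $Y\subset\Gamma\times\Gamma'$, define
$$Y_x=\{y:(x,y)\in Y\},\qquad k_x=|Y_x|,\qquad X_j=\{x:k_x\ge j\}.$$
Below, $x$ runs over $X_1$, and $j$ runs from $1$ to $k=\max_xk_x$. Thus
$$\sum_xk_x=\sum_j|X_j|=|Y|.\tag{4}$$

**Proposition 2.2.** *We have $i(Y)\le\sum_xi(Y_x)+\sum_ji(X_j)$.*

**Proof.** An unramified extension of $R$ changes none of these lengths, so we may suppose the residue field infinite.

For each $x$, the module $\mathcal O'_{Y_x}$ is a free quotient of $\mathcal O'$ of rank $k_x$. Consider tuples $(P_1,\dots,P_k)$ of elements of $\mathcal O'$. The condition that $P_1,\dots,P_{k_x}$ restrict to a basis of $\mathcal O'_{Y_x}$ is a non-empty Zariski open condition on the reduction of the tuple. We can therefore satisfy it for all $x$ at once.

The module $N=\bigoplus_x\mathcal O'_{Y_x}\subset R^Y$ has colength $\sum_xi(Y_x)$ and contains $(\mathcal O\otimes\mathcal O')_Y$. It has the basis
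$$e_{x,j}=(\mathbf 1_x\otimes P_j)|_Y,\qquad j\le k_x.$$

For each $j$, choose $|X_j|$ elements $f_{j,a}$ of $\mathcal O$ that restrict to a basis of $\mathcal O_{X_j}$. If $x\notin X_j$, the restriction of $P_j$ to $Y_x$ is an $R$-linear combination of the $P_{j'}$ with $j'\le k_x<j$. Consequently
$$(f_{j,a}\otimes P_j)|_Y=\sum_{x\in X_j}f_{j,a}(x)\,e_{x,j}+\big(\text{a combination of the }e_{x,j'}\text{ with }j'<j\big).$$

These $|Y|$ elements of $(\mathcal O\otimes\mathcal O')_Y$ thus have a block triangular matrix in the basis of $N$. The determinant of the $j$-th diagonal block has order $i(X_j)$. So $(\mathcal O\otimes\mathcal O')_Y$ has colength at most $\sum_ji(X_j)$ in $N$. ∎

Cardinalities satisfy an inequality in the opposite direction.

**Lemma 2.3.** *We have*
$$\sum_xk_x\log k_x+\sum_j|X_j|\log|X_j|\ \le\ |Y|\log|Y|,$$
*and the inequality is strict unless all non-empty fibres $Y_x$ have the same cardinality.*

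**Proof.** The set $Y^*=\{(x,j):1\le j\le k_x\}$ has $|Y|$ elements. By concavity of the logarithm, the left-hand side is
$$\sum_{(x,j)\in Y^*}\log\big(k_x|X_j|\big)\ \le\ |Y|\log\Big(\frac1{|Y|}\sum_{(x,j)\in Y^*}k_x|X_j|\Big).$$
By (4), the sum of $k_x|X_j|$ over the whole rectangle $X_1\times\{1,\dots,k\}$ is $|Y|^2$. All its terms are positive, so the sum over $Y^*$ is strictly smaller unless $Y^*$ is that rectangle. ∎

### 2.3. Group schemes

Let $G$ be a finite flat commutative group scheme over $\mathcal O_K$ with constant generic fibre $\Gamma$. Its ring $\mathcal O(G)$ is an order in $\mathcal O_K^\Gamma$, so (2) defines $\rho(X)$ for non-empty $X\subset\Gamma$. In terms of the local indices,
$$|X|\,\rho(X)=\frac2{[K:\mathbb Q]}\sum_{\mathfrak p}i_{\mathfrak p}(X)\log\mathbf N\mathfrak p.$$
Put
$$\Phi(X)=\rho(X)-\tfrac12\log|X|,\qquad M(G)=\max_{\emptyset\ne X\subset\Gamma}\Phi(X).$$
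The function $\Phi$ is invariant under automorphisms of the scheme $G$, and in particular under translations.

**Proposition 2.4.** *Let $G$ and $G'$ be as above.*

1. *We have $M(G\times G')=M(G)+M(G')$.*
2. *Every $X$ with $\Phi(X)=M(G)$ is a coset of a subgroup of $\Gamma$.*

**Proof.** By (3), $\Phi(X\times X')=\Phi(X)+\Phi(X')$. For any non-empty $Y\subset\Gamma\times\Gamma'$, apply Proposition 2.2 at every prime, then Lemma 2.3, then (4):
$$|Y|\,\Phi(Y)\ \le\ \sum_xk_x\Phi(Y_x)+\sum_j|X_j|\,\Phi(X_j)\ \le\ |Y|\big(M(G')+M(G)\big).\tag{5}$$
This proves the first assertion. It also shows that if $\Phi(Y)=M(G)+M(G')$, then all non-empty fibres of $Y$ have the same cardinality.

Suppose now that $\Phi(X)=M(G)$. Let $Y$ be the image of $X\times X$ under the automorphism $(x,y)\mapsto(x-y,y)$ of $G\times G$. Then $\Phi(Y)=2M(G)$.

The fibre of $Y$ above $z$ is $X\cap(X-z)$. It is non-empty for $z\in X-X$, and has $|X|$ elements for $z=0$. Hence $X+z=X$ for every $z\in X-X$. So $X$ is a single orbit of its stabilizer. ∎

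For subgroups, $\rho$ is a familiar invariant. Write
$$\deg G=\frac{\log\#\,e^*\Omega^1_{G/\mathcal O_K}}{[K:\mathbb Q]},$$
where $e$ is the zero section. We use three standard facts ([R1, Appendice], [Far]):

- The different of $G$ is generated by the Fitting ideal of $e^*\Omega^1_{G/\mathcal O_K}$. Hence $\rho(U)=\deg\overline U$ for a subgroup $U\subset\Gamma$ with closure $\overline U$.
- The degree is additive in exact sequences.
- If $G^D$ is the Cartier dual, then $\deg G+\deg G^D=\log|\Gamma|$.

### 2.4. Back to abelian varieties

Let $H$ be a finite subgroup of $A$. Choose $K$ such that $A$ is semistable and the points of $H$ are rational. The closure $\overline H$ in the Néron model is a finite flat group scheme, whose formation commutes with extensions of $K$. Faltings' isogeny formula [Fal, Lemma 5] reads
$$h(A/H)=h(A)+\tfrac12\log|H|-\deg\overline H=h(A)-\Phi(H).\tag{6}$$
Every variety isogenous to $A$ is some $A/H$, so
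$$\delta(A)=\sup_H\Phi(H).\tag{7}$$

**Proof of Theorem 1.9.** Let $H$ be the subgroup generated by $X$. By Proposition 2.4 and translation invariance, $M(\overline H)=\Phi(U)$ for a subgroup $U\subset H$. Therefore
$$\Phi(X)\le M(\overline H)\le\delta(A).$$
If $\Phi(X)=\delta(A)$, then $X$ is a maximizer, hence a coset.

The constant is optimal by (7). The coefficient is optimal because (6) gives $\rho(A[N])=\frac12\log|A[N]|$ for all $N$. ∎

**Corollary 2.5.** *We have $h_{\min}(A\times A')=h_{\min}(A)+h_{\min}(A')$.*

**Proof.** The argument above shows that $\delta(A)=\sup_HM(\overline H)$. Every finite subgroup of $A\times A'$ lies in a product $H\times H'$ of finite subgroups. So $\delta$ is additive by Proposition 2.4. The height $h$ is additive as well. ∎

## 3. Slopes and theta functions

### 3.1. Formal properties of the height

Canonical metrics are compatible with pull-back by homomorphisms and with tensor products. Thus, for an isogeny $f$ and for sections on two abelian varieties,
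$$h(f^*s)=h(s),\qquad h(s\boxtimes s')=h(s)+h(s').\tag{8}$$

Let $\tau_a$ be the translation by $a$. A non-zero vector $e\in L_a$ rigidifies $\tau_a^*L$. The canonical metric of $\tau_a^*L$ at $v$ is then the pulled-back metric divided by $\|e\|_v$. Since $\hat h_L(a)=-\sum_v\epsilon_v\log\|e\|_v$, we obtain
$$h(\tau_a^*s)=h(s)+\hat h_L(a).\tag{9}$$
The last term is non-negative when $L$ is symmetric and ample. Every ample line bundle is a translate of a symmetric one.

### 3.2. Cubical models

We use the following facts from [MB1] and [B2, §4.3]. Let $L$ be symmetric and ample, and $F\subset A(\overline{\mathbb Q})$ finite. Over every sufficiently large number field $K$ there is a *Moret-Bailly model* $(\mathcal A,\mathcal L)$ with these properties:

- $\mathcal A$ is an open subgroup scheme of the Néron model, it is semistable, and the points of $F$ extend to sections of $\mathcal A$.
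- $\mathcal L$ is a cubical extension of $L$. At each finite place, it defines the canonical metric at all integral points of $\mathcal A$.
- The lattice $H^0(\mathcal A,\mathcal L)$, with its $L^2$ norms, has slope $-\frac12h(A)+\frac14\log h^0(A,L)$.

On a smooth model, a section is regular above $v$ exactly when its norm is at most $1$ at all integral points with values in $\overline K_v$. The norm defined by the lattice at $v$ is therefore the supremum over those points.

**Proposition 3.1.** *Let $\Theta$ be an ample line bundle on an abelian variety $Z$ with $h^0(Z,\Theta)=1$, and $\theta$ a non-zero section. Then $h(\theta)\ge\frac12h(Z)$, with equality if $\Theta$ is symmetric.*

**Proof.** By (9) we may suppose $\Theta$ symmetric. Computed with the norms of any Moret-Bailly model, the height of $\theta$ is $\frac12h(Z)$. These norms are at most $\|\theta\|_v$, and they equal it at the places of good reduction. This gives the inequality.

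For the equality, take for $F$ a Galois stable set containing a point where $\|\theta(x)\|_v$ is close to its supremum, for each bad place $v$. The model norms are then as close as we wish to the $\|\theta\|_v$. ∎

## 4. Choice of the isogeny

We now fix $A$, $L$ and $s$ as in Theorem 1.5. Put $B=A^8$ and $S=s^{\boxtimes8}$, so that $h(S)=8h(s)$.

### 4.1. Zarhin's trick

**Lemma 4.1** (Zarhin [Za]). *There are an isogeny $\psi:B\to Z$ and an ample line bundle $\Theta$ on $Z$ such that*
$$h^0(Z,\Theta)=1,\qquad\psi^*\Theta\simeq L^{\boxtimes8},\qquad Z\simeq\hat A^4\times A^4.$$

**Proof.** Let $K(L)$ be the kernel of the polarization $A\to\hat A$, and $N$ an integer killing it. Since $-1$ is a sum of four squares modulo $N$, there is an integral $4\times4$ matrix $\alpha$ with ${}^t\alpha\,\alpha\equiv-1\pmod N$.

The subgroup $H=\{(x,\alpha x):x\in K(L)^4\}$ is isotropic for the commutator pairing of $L^{\boxtimes8}$. Its order is $h^0(B,L^{\boxtimes8})$. So $L^{\boxtimes8}$ descends to a principal polarization on $Z=B/H$ [M, §23]. The automorphism $(x,y)\mapsto(x,y-\alpha x)$ of $B$ identifies $Z$ with $\hat A^4\times A^4$. ∎

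The point of this choice is that, by duality and Corollary 2.5,
$$h(Z)=8h(A),\qquad\delta(Z)=8\delta(A).\tag{10}$$

Write $\Theta=\tau_{\psi(a)}^*\Theta_0$ with $\Theta_0$ symmetric. Then $S=\tau_a^*S_0$ for a section $S_0$ of $\psi^*\Theta_0$, and $h(S_0)\le h(S)$ by (9). We replace $(\Theta,S)$ by $(\Theta_0,S_0)$. From now on $\Theta$ is symmetric, and
$$h(S)\le8h(s).\tag{11}$$

### 4.2. Decomposition of the section

For $k\in H=\ker\psi$, the fibres of $\psi^*\Theta$ at $b$ and $b+k$ are both $\Theta_{\psi(b)}$. So $H$ acts on the sections by translation. Let $\Gamma$ be the character group of $H$, and decompose
$$S=\sum_{x\in X}S_x,\qquad S_x\ne0,\qquad S_x(b+k)=x(k)S_x(b).$$
This defines a non-empty subset $X\subset\Gamma$.

Each $S_x$ is the pull-back of a section of $\Theta\otimes P_x$, where $P_x$ is the torsion line bundle on $Z$ defined by $x$. By (8) and Proposition 3.1,
$$h(S_x)\ge\tfrac12h(Z)\qquad(x\in X).\tag{12}$$

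Choose $K$ so that all these objects and the points of $H$ are defined over $K$, and so that $B$ is semistable. Let $G$ be the Cartier dual of $\overline H$. Its generic fibre is $\Gamma$.

An element $f\in\mathcal O(G)$ is a linear form on $\mathcal O(\overline H)$. Concretely, it is a family $(f_k)_{k\in H}$ of elements of $K$ such that
$$\sum_kf_k\,\varphi(k)\in\mathcal O_K\quad\text{for all }\varphi\in\mathcal O(\overline H).\tag{13}$$
Its value at $x\in\Gamma$ is $f(x)=\sum_kf_k\,x(k)$. It acts on sections by
$$f\cdot S=\sum_{k\in H}f_k\,S(\,\cdot+k)=\sum_{x\in X}f(x)\,S_x.$$
The same description holds after localizing at a prime.

**Lemma 4.2.** *We have $M(G)\le\delta(Z)$.*

**Proof.** By Proposition 2.4, $M(G)=\Phi(U)$ for a subgroup $U\subset\Gamma$. Let $H'\subset H$ be its annihilator. Then $\overline U$ is the Cartier dual of $\overline H/\overline{H'}$, so
$$\rho(U)=\log|U|-\deg\overline H+\deg\overline{H'}.$$
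Since $|U|=|H|/|H'|$, formula (6) gives
$$\Phi(U)=\Phi(H')-\Phi(H)=h(Z)-h(B/H')\le\delta(Z).\qquad∎$$

## 5. Comparison of the norms

### 5.1. Ultrametric norms

Let $v$ be the place of a prime $\mathfrak p$ of $\mathcal O_K$, and $\pi$ a uniformizer. The coefficients $f_k$ above may have denominators at $\mathfrak p$. The next proposition shows that they do not increase norms.

**Proposition 5.1.** *For every $f\in\mathcal O(G)_{\mathfrak p}$, we have $\|f\cdot S\|_v\le\|S\|_v$.*

**Proof.** We may extend $K$ and rescale $S$, and the value group of $\overline K$ is dense. So it is enough to prove that $\|S\|_v\le1$ implies $\|(f\cdot S)(b)\|_v\le1$ for every $b\in B(\overline K)$.

After extending $K$, suppose that $b$ is rational. Take a Moret-Bailly model $(\mathcal Z,\widetilde\Theta)$ of $(Z,\Theta)$ in which $z=\psi(b)$ extends to a section. Let $\mathcal B$ be the inverse image of $\mathcal Z$ in the Néron model of $B$. We work over the local ring at $v$.

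The scheme $\mathcal B$ is smooth, and $\psi^*\widetilde\Theta$ defines the canonical metric at its integral points. As $\|S\|_v\le1$, the section $S$ is regular on $\mathcal B$.

The finite flat scheme $b+\overline H$ lies in $\mathcal B$. On it, the morphism $\psi$ factors through the section $z$, because it does so on the generic fibre. Restricting $S$ to $b+\overline H$ therefore shows that the function $k\mapsto S(b+k)$ belongs to $\mathcal O(\overline H)\otimes z^*\widetilde\Theta$.

By (13), the vector $\sum_kf_kS(b+k)$ lies in $z^*\widetilde\Theta$. So its norm is at most $1$. ∎

**Corollary 5.2.** *We have*
$$\frac1{|X|}\sum_{x\in X}\ \sum_{v\nmid\infty}\epsilon_v\log\|S_x\|_v\ \le\ \sum_{v\nmid\infty}\epsilon_v\log\|S\|_v+\rho(X).$$

**Proof.** Fix $\mathfrak p$ and $x\in X$. Choose $f\in\mathcal O(G)_{\mathfrak p}$ vanishing on $X\smallsetminus\{x\}$, with $f(x)$ of order $d_x=d(x,X\smallsetminus\{x\})$. Then $f\cdot S=f(x)S_x$, and Proposition 5.1 gives
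$$\log\|S_x\|_v\le\log\|S\|_v+d_x\log|\pi|_v^{-1}.$$
We have $\epsilon_v\log|\pi|_v^{-1}=\log\mathbf N\mathfrak p/[K:\mathbb Q]$, and Lemma 2.1 gives $\sum_xd_x\le2i_{\mathfrak p}(X)$. Average over $x$ and sum over $\mathfrak p$. ∎

### 5.2. Archimedean norms

**Proposition 5.3.** *At every infinite place $v$,*
$$\frac1{|X|}\sum_{x\in X}\log\|S_x\|_v\ \le\ \log\|S\|_v-\tfrac12\log|X|.$$

**Proof.** The group $H$ acts unitarily, so the $S_x$ are orthogonal. Hence $\sum_x\|S_x\|_v^2=\|S\|_v^2$. The claim is the inequality between the arithmetic and geometric means. ∎

### 5.3. Conclusion

**Proof of Theorem 1.5.** The weights $\epsilon_v$ of the infinite places add up to $1$. Corollary 5.2 and Proposition 5.3 therefore give
$$\frac1{|X|}\sum_{x\in X}h(S_x)\ \le\ h(S)+\rho(X)-\tfrac12\log|X|\ \le\ h(S)+M(G).$$
With (12) and Lemma 4.2, this becomes $h(S)\ge\frac12h(Z)-\delta(Z)$. By (10) and (11),
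$$h(s)\ \ge\ \tfrac12h(A)-\delta(A).\tag{14}$$

Let $A'$ be isogenous to $A$. Apply (14) to the pull-back of $s$ by an isogeny $A'\to A$. By (8),
$$h(s)\ \ge\ \tfrac12h(A')-\delta(A')=h_{\min}(A)-\tfrac12h(A').$$
Letting $h(A')$ tend to $h_{\min}(A)$ proves the inequality of the theorem.

It remains to prove optimality. Suppose that $A'$ is isogenous to $A$ and principally polarized. By Proposition 3.1 and (8), the theta function of a symmetric principal line bundle on $A'$ pulls back to a section on $A$ of height $\frac12h(A')$.

Every elliptic curve is principally polarized, which settles that case. If $A=A_1^8$, take $A'=\hat A_2^4\times A_2^4$ with $A_2$ isogenous to $A_1$. This variety is principally polarized by Lemma 4.1. Its height $8h(A_2)$ is as close as we wish to $8h_{\min}(A_1)$, which equals $h_{\min}(A)$ by Corollary 2.5. ∎

## 6. Consequences

### 6.1. The essential minimum

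**Proof of Corollary 1.6.** Let $s$ be the canonical section of $\mathcal O(V)$. Write $\mathcal O(V)=L_0\otimes P$, with $L_0$ symmetric and $P\in\operatorname{Pic}^0(A)$.

For the canonical metrics, the arithmetic intersection number $\overline L_0^{\,g+1}$ vanishes, as one sees by pulling back by $[2]$. So does $\overline L_0^{\,g}\cdot\overline P$, by pulling back by $[-1]$. The Mahler formula of Chambert-Loir and Thuillier [CT] then gives
$$\hat h_{L_0}(V)=(L_0^g)\sum_v\epsilon_v\int\log\|s(x)\|_v\,d\mu_v(x)=(L_0^g)\big(h(s)-I(V)\big).$$

Since $\deg_{L_0}V=(L_0^g)$ and $\dim V=g-1$, Zhang's inequality [Z1] shows that the essential minimum of $\hat h_{L_0}$ on $V$ is at least $(h(s)-I(V))/g$. As $DL_1-L_0$ is nef and symmetric, we have $D\hat h_{L_1}\ge\hat h_{L_0}$. Theorem 1.5 now gives the result. ∎

### 6.2. Linear systems

**Proof of Corollary 1.7.** Let $s_1,\dots,s_d$ be a basis of $W$. The determinant $\Delta=\det(s_i(x_j))$ is a non-zero section of $L^{\boxtimes d}$ on $A^d$.

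At a finite place, the ultrametric Hadamard inequality gives $\|\Delta\|_v\le\|s_1\wedge\dots\wedge s_d\|_v$. At an infinite place, an orthonormal basis shows that $\|\Delta\|_v=\sqrt{d!}\,\|s_1\wedge\dots\wedge s_d\|_v$. By Theorem 1.5 and Corollary 2.5,
$$\tfrac d2\,h_{\min}(A)\ \le\ h(\Delta)\ \le\ -d\,\hat\mu(W)+\tfrac12\log d!.\qquad∎$$

### 6.3. Projective embeddings

**Proof of Corollary 1.8.** Let $\varphi=(s_0:\dots:s_n)$, defined over $K$, with $s_0\ne0$. For an algebraic point $x$,
$$h_{\mathbb P}(\varphi(x))-\hat h_L(x)=\sum_w\epsilon_w\log\max_i\|s_i(x)\|_w,$$
where $w$ runs over the places of $K(x)$.

Outside a finite set $\Sigma$ of places of $K$, the function $\max_i\|s_i(x)\|_v$ is identically $1$, and so $\|s_0\|_v\le1$. Let $\varepsilon>0$. For $v\in\Sigma$, the set
$$U_v=\{x\in A(\overline K_v):\ \log\|s_0(x)\|_v>\log\|s_0\|_v-\varepsilon\}$$
is open, non-empty and Galois stable. By Moret-Bailly's approximation theorem [MB2, Théorème 1.3], there is an algebraic point all of whose conjugates lie in $U_v$, for each $v\in\Sigma$.

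At this point the sum above is at least $h(s_0)-\varepsilon|\Sigma|$. Apply Theorem 1.5 and let $\varepsilon$ tend to $0$. ∎
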